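\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{N-1}}
\newcommand{\erel}{e_{\mathrm{rel}}}
\newcommand{\Erel}{\mathcal{E}_{\mathrm{rel}}}
\newcommand{\Evol}{\mathcal{E}_{\mathrm{vol}}}
\newcommand{\Eloc}{E^{\mathrm{loc}}_{\varepsilon}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title[Ohta-Kawasaki to Mullins-Sekerka in all dimensions]
{Convergence of the Ohta-Kawasaki equation to the nonlocal Mullins-Sekerka law
in all dimensions, with the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

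\begin{abstract}
We prove that the Ohta-Kawasaki equation, which includes the Cahn-Hilliard
equation, converges to the nonlocal Mullins-Sekerka law in every space dimension
$N\geq2$, for as long as the smooth limiting flow exists. The initial data are only
required to converge together with their energies. This removes both the restriction
$N\leq 3$ and the a priori regularity hypothesis on the limit from a theorem of
N.~Q.~Le. The result follows from a stability estimate that is uniform in the interface
width $\e$. This estimate also gives the optimal rate $\e$ in $L^1$ and a quantitative
transport estimate. Our main tool is a relative energy in which the reference chemical
potential is shifted by the solution of a variational problem on the interface. Finally,
an example shows that convergence can fail if the initial energies are only bounded.
\end{abstract}

\maketitle

\section{Introduction}

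\subsection{The Ohta-Kawasaki equation}
Let $\Omega\subset\R^N$, $N\geq2$, be a smooth bounded domain and let $\lambda\geq0$.
We study the limit $\e\searrow0$ of the equation
\begin{equation}\label{OK}
\left\{
\begin{aligned}
&\partial_tu^\e=-\Delta w^\e,\qquad
 w^\e=\e\Delta u^\e-\e^{-1}W'(u^\e)-\lambda v^\e&&\text{in }\Omega\times(0,\infty),\\
&-\Delta v^\e=u^\e-\overline{u^\e},\qquad \overline{v^\e}=0&&\text{in }\Omega\times(0,\infty),\\
&\partial_nu^\e=\partial_nv^\e=\partial_nw^\e=0&&\text{on }\partial\Omega\times(0,\infty),\\
&u^\e(\cdot,0)=u_0^\e&&\text{in }\Omega.
\end{aligned}
\right.
\end{equation}
Here $W(u)=\frac12(1-u^2)^2$ and a bar denotes the mean over $\Omega$. This is the
$H^{-1}$ gradient flow of the energy that Ohta and Kawasaki \cite{OK} proposed for diblock
copolymer melts,
\[
E_\e(u)=\Eloc(u)+\frac\lambda2\|u-\overline u\|^2_{H^{-1}(\Omega)},\qquad
\Eloc(u)=\int_\Omega e_\e(u)\,dx,\qquad e_\e(u)=\frac\e2|\nabla u|^2+\frac{W(u)}\e ,
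\]
where $\|u^\e-\overline{u^\e}\|_{H^{-1}}=\|\nabla v^\e\|_{L^2}$. For $\lambda=0$ it is the
Cahn-Hilliard equation. We allow any $u_0^\e\in H^1(\Omega)\cap L^4(\Omega)$; the notion of
solution is recalled in Section \ref{weak}.

\subsection{The nonlocal Mullins-Sekerka law}
Let $\Gamma(t)\subset\Omega$ be a finite union of disjoint closed hypersurfaces, which is the
common boundary in $\Omega$ of two open sets $\Omega_t^\pm$ that partition
$\Omega\setminus\Gamma(t)$. Put $u^0=\pm1$ in $\Omega^\pm_t$. Let $n$ be the unit normal pointing
into $\Omega_t^+$, let $\kappa=\dv_\Gamma n$, and let $V$ be the velocity in the direction $n$.
The formal limit of \eqref{OK}, found by Nishiura and Ohnishi \cite{NO}, is
\begin{equation}\label{MS}
\left\{
\begin{aligned}
&-\Delta v=u^0-\overline{u^0},\qquad\overline v=0&&\text{in }\Omega,\\
&\Delta w=0&&\text{in }\Omega\setminus\Gamma(t),\\
&\partial_nv=\partial_nw=0&&\text{on }\partial\Omega,\\
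&w=\sigma\kappa-\lambda v,\qquad V=\tfrac12(\partial_nw^+-\partial_nw^-)&&\text{on }\Gamma(t),
\end{aligned}
\right.
\end{equation}
where $\sigma=\frac23$ and $w^\pm$ is the restriction of $w$ to $\Omega_t^\pm$. Its energy is
\[
E(\Gamma)=2\sigma\Hn(\Gamma)+\frac\lambda2\int_\Omega|\nabla v|^2dx .
\]
By a \emph{smooth solution on $[0,T]$} we mean a solution for which $\Gamma(t)$ is smooth in space
and time on the closed interval $[0,T]$. For local well-posedness we refer to Escher and
Nishiura \cite{EN}. See also \cite{DK} for the periodic case.

\subsection{Related and previous results}
For $\lambda=0$, the limit was derived formally by Pego \cite{Pego}. Alikakos, Bates and Chen
\cite{ABC} justified it, with error estimates, for special initial data built from a high order
asymptotic expansion; see also \cite{CCO}. Stoth \cite{Stoth} treated radial solutions. Chen
\cite{Chen} proved that for general data a subsequence converges to a varifold solution. For
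$\lambda>0$, the one-dimensional and radial cases are due to Fife and Hilhorst \cite{FH} and to
Henry \cite{Henry}.

Our starting point is Theorem 1.1 of Le \cite{Le}, which builds on \cite{LeCH} and on the scheme of
Sandier and Serfaty \cite{SS}. It gives the convergence of \eqref{OK} to \eqref{MS} under three
assumptions: $N\leq3$; the initial data are well-prepared, that is,
\begin{equation}\tag{A1}\label{A1}
u_0^\e\to u^0(0)\ \text{ in }L^2(\Omega),\qquad E_\e(u_0^\e)\to E(\Gamma(0));
\end{equation}
and (A2) the interface of $\lim_{\e\to0}u^\e(t)$ is $C^3$ in space and H\"older continuous in time.
Assumption (A2) concerns the unknown limit of $u^\e$. It is not a consequence of the regularity
theory for \eqref{MS}, and the question of proving it is raised in \cite{Le}.

Two later developments are close to the present paper. Fischer, Laux and Simon \cite{FLS} obtained
the optimal rate of convergence of the Allen-Cahn equation to mean curvature flow by a relative
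energy method. Fischer, Hensel, Laux and Simon \cite{FHLS} proved weak-strong uniqueness and
stability for the Mullins-Sekerka flow, with $\lambda=0$ and $N=2,3$, in the class of weak solutions of
Hensel and Stinson \cite{HS}. Their theorem compares two sharp interfaces. Its proof reduces to the
case where the weak interface is a $C^1$ graph over the smooth one.

\subsection{Main results}
Throughout, $\Gamma(t)$ is a fixed smooth solution of \eqref{MS} on $[0,T]$. Our first theorem says
that \eqref{A1} alone implies convergence, in every dimension.

\begin{theorem}\label{main}
Let $N\geq2$ and $\lambda\geq0$, and let $(u^\e,v^\e,w^\e)$ solve \eqref{OK} with initial data
satisfying \eqref{A1}. Then, as $\e\to0$,
\[
u^\e\to u^0\text{ in }C([0,T];L^2),\qquad v^\e\to v\text{ in }C([0,T];H^1),\qquad
w^\e\to w\text{ in }L^2(0,T;H^1).
\]
Moreover, $E_\e(u^\e(t))\to E(\Gamma(t))$ uniformly on $[0,T]$, and
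$e_\e(u^\e(t))\,dx\rightharpoonup2\sigma\Hn\lfloor\Gamma(t)$ as measures on $\overline\Omega$ for
every $t\in[0,T]$.
\end{theorem}

In particular, (A2) holds automatically for as long as the smooth solution exists.

To state the quantitative version, let $d=u^0\operatorname{dist}(\cdot,\Gamma(t))$ be the signed
distance. Fix $\ell\in(0,1)$ so small that, for all $t$, the map $(x,z)\mapsto x+zn(x)$ is a
diffeomorphism of $\Gamma(t)\times[-4\ell,4\ell]$ onto $\{|d|\leq4\ell\}\subset\Omega$. Fix
$\eta\in C_c^\infty(-2\ell,2\ell)$ with $0\leq\eta\leq1$ and $\eta=1$ on $[-\ell,\ell]$, and set
\[
\xi=\eta(d)\nabla d,\qquad\psi(s)=s-\frac{s^3}3,\qquad\mu^0=-w-\lambda v,\qquad p=\frac\e4\mu^0 .
\]
For $u\in H^1(\Omega)\cap L^4(\Omega)$ and $t\in[0,T]$ we write $\ph=u-p(t)$ and define the
\emph{relative energy}
\begin{equation}\label{relen}
\mathcal E_\e(u,t)=\int_\Omega\big(e_\e(\ph)-\xi\cdot\nabla\psi(\ph)\big)dx
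+\int_\Omega|d|\,|\ph-u^0|^2dx=:\Erel+\Evol .
\end{equation}
Both integrands are nonnegative; see \eqref{square}. We denote by $\|\cdot\|_*$ the norm of
$(H^1(\Omega))^*$.

\begin{theorem}\label{rate}
Let $N\geq2$ and $\lambda\geq0$. There are constants $\delta_0,C>0$, independent of $\e$ and of
$u_0^\e$, with the following property. If
\[
\delta_\e:=\big(\mathcal E_\e(u_0^\e,0)+\e^2\big)^{1/2}\leq\delta_0,
\]
then the solution of \eqref{OK} satisfies, for all $t\in[0,T]$,
\begin{gather}
\mathcal E_\e(u^\e(t),t)\leq C\delta_\e^2,\label{r1}\\
\|u^\e-u^0\|_{L^1(\Omega)}+\|u^\e-u^0\|^2_{L^2(\Omega)}+\|v^\e-v\|_{H^1(\Omega)}
+|E_\e(u^\e)-E(\Gamma)|\leq C\delta_\e,\label{r2}
\end{gather}
and
\begin{equation}\label{r3}
\|w^\e-w\|_{L^2(0,T;L^2)}+\|w^\e-w\|^2_{L^2(0,T;H^1)}\leq C\delta_\e .
\end{equation}
Furthermore, if $\mathbf V\in C_c^\infty(\Omega\times[0,T];\R^N)$ equals $Vn$ on $\Gamma(t)$, then
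\begin{equation}\label{r4}
\int_0^T\|\partial_tu^\e+\mathbf V\cdot\nabla u^\e\|_*^2\,dt\leq C_{\mathbf V}\,\delta_\e^2 .
\end{equation}
\end{theorem}

Our last theorem shows that the rate is optimal, and that \eqref{A1} cannot be replaced by a bound on
the energy.

\begin{theorem}\label{sharp}
Let $N\geq2$ and $\lambda\geq0$.

\noindent\textup{(i)} The initial data
\begin{equation}\label{data}
u_0^\e=\eta(d)\tanh(d/\e)+(1-\eta(d))u^0+\frac\e4\mu^0\qquad\text{at }t=0
\end{equation}
satisfy $\delta_\e\leq C\e$. Conversely, there is $c>0$ such that every solution in Theorem \ref{rate}
satisfies, for all $t\in[0,T]$,
\[
\mathcal E_\e(u^\e(t),t)\geq c\e^2,\qquad\|u^\e-u^0\|_{L^1(\Omega)}\geq c\e,\qquad
\|u^\e-u^0\|^2_{L^2(\Omega)}\geq c\e .
\]

\noindent\textup{(ii)} Let $\Omega=B_1$, $0<r_0<1$, and let $u^0=\sgn(|x|-r_0)$, a stationary solution of
\eqref{MS}. There are $T>0$, $\e_k\to0$ and initial data $u_0^{\e_k}\to u^0$ in $L^2(\Omega)$ with
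$\sup_kE_{\e_k}(u_0^{\e_k})<\infty$ such that, for every $t\in(0,T]$, $u^{\e_k}(t)$ converges in
$L^2(\Omega)$ to a function different from $u^0$.
\end{theorem}

\begin{remark}
To our knowledge, Theorems \ref{main} and \ref{rate} are new also for the Cahn-Hilliard equation.
Estimate \eqref{r4} is a quantitative form of the transport estimate in \cite[Theorem 1.4]{Le}.
\end{remark}

\begin{remark}
We take the initial interface smooth, whereas \cite{Le} is stated for $C^3$ initial interfaces. Our
constants depend on finitely many derivatives of $\Gamma$, but on more than three. They may blow up as
$T$ approaches a singular time.
\end{remark}

\begin{remark}
The term $\e\mu^0/4$ is the first correction in Pego's expansion \cite{Pego}. If it is omitted from
\eqref{data}, then $\delta_\e\leq C\sqrt\e$, and Theorem \ref{rate} gives the rate $\sqrt\e$ in $L^1$. We do
not claim that this is optimal for such data. The example in Theorem \ref{sharp}(ii) has a thin layer
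along $\partial\Omega$, of the kind excluded by condition (BC) in \cite[Theorem 1.3]{Le}. We do not know
whether convergence persists when the excess of initial energy is positive but small.
\end{remark}

\subsection{Ideas of the proofs}
Write $\mu=-\e\Delta u^\e+\e^{-1}W'(u^\e)$ and $\delta^2=\mathcal E_\e+\e^2$.

\textbf{1.} The term $\Erel$ is the relative energy of \cite{FLS}, evaluated at $\ph$. Up to lower order
terms and a function of time, it equals $\Eloc(u)-\int\mu^0u$. The time derivative of this quantity is
\[
-\int_\Omega j\cdot\nabla(\mu-\mu^0)\,dx+O(\delta^2),\qquad j=\nabla(\mu-\mu^0)+(\ph-u^0)B,
\]
where $B$ extends the velocity of $\Gamma$. This does not give a Gronwall inequality, because
$\|\ph-u^0\|_{L^2}^2$ is of order $\delta$ and not $\delta^2$. The cause is that $\mu^0$ has a corner on
$\Gamma$, while $\mu$ bends where $u^\e$ changes sign. As in \cite{FHLS}, one should compare $\mu$ with a
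potential adapted to the actual interface. Here, however, that interface is diffuse and need not be
a graph.

\textbf{2.} We move the corner of $\mu^0$ to the graph of a function $h$ over $\Gamma$, which replaces
$\mu^0$ by $\mu^0+\Psi$. Comparison with a best shifted profile is familiar in one dimension; see for
instance \cite{OW}. We define $h$ as a minimizer of a functional $\mathcal J$ on $\Gamma$ whose derivative with
respect to $u$ is essentially $\Psi$, and we subtract $\min\mathcal J$ from the relative energy. Since $h$ is a
minimizer, $\partial_th$ never appears. The dissipation becomes $-\int j\cdot\nabla(\mu-\mu^0-\Psi)$.

\textbf{3.} It remains to show that $\nabla(\mu-\mu^0-\Psi)=j+O(\delta)$ in $L^2$. This follows from Lemma
\ref{mainlemma}, which says that $\|h\|_{H^1}\leq C\delta$ and that $\ph$ is within $C\delta$ in $L^2$ of the profile
centered on the graph of $h$. The lemma is a static statement that does not involve $\mu$. We thus need
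no regularity theory for varifolds, and the dimension plays no role.

\medskip
Section \ref{weak} sets up the two flows. Section \ref{key} collects inequalities for the relative energy, and
Section \ref{shift} constructs the shift $h$. Theorems \ref{rate}, \ref{main} and \ref{sharp} are proved in
Sections \ref{pfrate}, \ref{pfmain} and \ref{pfsharp}.

\emph{Note on constants and notations.} Constants $C$ and $c$, and those implied by $O(\cdot)$, depend only
on $\Omega$, $\lambda$, $\eta$ and the smooth solution on $[0,T]$. Further dependence is shown by a subscript.
We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$ and $\langle\cdot,\cdot\rangle$ for the pairing of $(H^1(\Omega))^*$ with
$H^1(\Omega)$.

\section{The two flows in weak form}\label{weak}

\subsection{The diffuse flow}
Write $u=u^\e$ and $\mu=-w^\e-\lambda v^\e=-\e\Delta u+\e^{-1}W'(u)$. Then \eqref{OK} reads
\begin{equation}\label{weakOK}
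\langle\partial_tu,\zeta\rangle=-\int_\Omega\nabla\mu\cdot\nabla\zeta-\lambda\int_\Omega(u-\overline u)\zeta
\qquad\text{for all }\zeta\in H^1(\Omega).
\end{equation}
On functions of given mean, $\Eloc(u)+C_\e\|u-\overline u\|^2_{H^{-1}}$ is convex and lower semicontinuous in
$H^{-1}$. The standard theory of subdifferential flows \cite[Chapter III]{Brezis} therefore gives, in every
dimension, a unique solution with
\[
u\in C([0,T];H^1\cap L^4)\cap H^1(0,T;(H^1)^*),\qquad\mu\in L^2(0,T;H^1).
\]
For a.e.\ $t$ we have $u(t)\in H^2\cap L^6$ and $\partial_nu(t)=0$. The function $t\mapsto\Eloc(u(t))$ is absolutely
continuous, with derivative $\langle\partial_tu,\mu\rangle$. Smooth solutions belong to this class.

\subsection{The limiting flow}
Let $\Sigma=\Gamma(0)$, with its induced metric and measure $dy$. Let $X(y,0,t)\in\Gamma(t)$ be the trajectory
that starts from $y\in\Sigma$ and has velocity $Vn$, and put $X(y,z,t)=X(y,0,t)+zn$. We use $(y,z)$ as
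coordinates on $\{|d|\leq4\ell\}$. Then $d=z$, $u^0=\sgn z$ and $dx=J\,dy\,dz$ with $J$ smooth and positive.
Put
\[
I=(-2\ell,2\ell),\qquad U=\{|d|<2\ell\},\qquad B=\eta(z/2)\,\partial_tX,\qquad D_t=\partial_t+B\cdot\nabla ,
\]
where $B$ is extended by zero. The field $B$ is smooth, has compact support in $\Omega$, and equals $Vn$ on
$\Gamma$. In $U$, the operator $D_t$ is the time derivative at fixed $(y,z)$. Since $\xi$ is the gradient of a function
of $d$ and is supported in $U$,
\begin{equation}\label{xi}
D_t\xi=-(\nabla B)^{\mathsf T}\xi,\qquad D_t|\xi|^2=0 .
\end{equation}

By elliptic regularity, $\mu^0$ is continuous, and it is smooth in $(x,t)$ on the closure of each phase. As
$D_t$ is tangent to the moving interface, the same is true of $D_t\mu^0$. Hence
\begin{equation}\label{p}
|p|+|\nabla p|+|\partial_tp|+|\nabla D_tp|\leq C\e .
\end{equation}
On $\Gamma$ we have $\mu^0=-\sigma\kappa$ and $\dv\xi=\kappa$. Therefore
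\begin{equation}\label{theta}
\theta:=\dv\xi+\mu^0/\sigma\qquad\text{satisfies}\qquad|\theta|+|D_t\theta|\leq C|d| .
\end{equation}
For a compactly supported vector field $F\in H^1$ we have $\int_\Omega u^0\dv F=-2\int_\Gamma F\cdot n$. Thus
$t\mapsto u^0(t)$ is Lipschitz in $(H^1)^*$ and, by \eqref{MS}, for all $\zeta\in H^1(\Omega)$,
\begin{equation}\label{weakMS}
\langle\partial_tu^0,\zeta\rangle=-2\int_\Gamma V\zeta=\int_\Omega u^0\dv(\zeta B)
=-\int_\Omega\nabla\mu^0\cdot\nabla\zeta-\lambda\int_\Omega(u^0-\overline{u^0})\zeta .
\end{equation}

\section{The relative energy and key inequalities}\label{key}

In this section and the next, $t$ is fixed and $u=\ph+p$ is any function in $H^1\cap L^4$ with
\[
\delta:=(\Erel+\Evol+\e^2)^{1/2}<\delta_* .
\]
The constant $\delta_*\in(0,1)$ will be decreased finitely many times. Note that $\e\leq\delta$. The integrand of
$\Erel$ is
\begin{equation}\label{square}
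\erel=\frac12|Z|^2+(1-|\xi|^2)\frac{W(\ph)}\e,\qquad Z=\sqrt\e\,\nabla\ph-\frac{1-\ph^2}{\sqrt\e}\,\xi .
\end{equation}
Outside $U$ it equals $e_\e(\ph)$. Since $\psi(\pm1)=\pm\sigma$, an integration by parts gives, for
$\zeta\in C^1(\overline\Omega)$ and without any smallness of $\delta$,
\begin{equation}\label{measure}
\int_\Omega\zeta e_\e(\ph)-2\sigma\int_\Gamma\zeta
=\int_\Omega\zeta\,\erel-\int_\Omega(\psi(\ph)-\sigma u^0)\dv(\zeta\xi).
\end{equation}

Fix a smooth nondecreasing function $\tau$ with $\tau(s)=\sgn s$ for $|s|\geq\frac12$, and let
$S(s)=s-\tau(s)$. Both functions are Lipschitz, and
\begin{equation}\label{tau}
\tau'(s)+|S(s)|\leq C|1-s^2| .
\end{equation}
We denote the profile centered at $r\in\R$ by $q_r(z)=\tanh((z-r)/\e)$. For a.e.\ $y\in\Sigma$, the function
$\ph(y,\cdot)$ belongs to $H^1(I)$, and we define $\omega(y)\geq\e$ by
\begin{equation}\label{omega}
\omega(y)^2=\e^2+\int_I\big(\erel+|z|\,|\ph-\sgn z|^2\big)dz,\qquad\text{so that}\quad
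\int_\Sigma\omega^2dy\leq C\delta^2 .
\end{equation}

\begin{lemma}\label{lines}
There is a constant $\omega_0>0$ with the following property. If $\omega(y)\leq\omega_0$, then there is
$r_y\in[-\ell/2,\ell/2]$ such that
\begin{equation}\label{good}
\sup_I|\ph-q_{r_y}|\leq\frac14,\qquad\int_I|\ph-q_{r_y}|^2dz\leq C\e\omega^2 .
\end{equation}
Moreover, for a.e.\ $y\in\Sigma$,
\begin{equation}\label{all}
\int_Ie_\e(\ph)\,dz\leq C(1+\omega^2),\quad
\int_I|1-\ph^2|\,dz\leq C(\e+\sqrt\e\,\omega),\quad
\int_I|\ph-\sgn z|\,dz\leq C\omega .
\end{equation}
\end{lemma}

We call $y$ \emph{good} if $\omega(y)\leq\omega_0$ and \emph{bad} otherwise. At bad points, $1\leq C\omega$.

\begin{proof}
If $\ph(y,\cdot)$ has no zero in $[-\ell/2,\ell/2]$, then $\omega^2\geq\ell^2/8$. So for small $\omega_0$ it has a zero
$r_y$ there. The function
\[
F=\e\partial_z\ph-(1-\ph^2)=\sqrt\e\,Z\cdot\nabla d-(1-\eta)(1-\ph^2)
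\]
satisfies $F^2\leq4\e\,\erel$. In the variable $s=(z-r_y)/\e$ we thus have $\int F^2ds\leq4\omega^2$. The
difference $\zeta=\ph-\tanh s$ solves $\zeta'=-2\zeta\tanh s-\zeta^2+F$ with $\zeta(0)=0$. Hence
\[
\zeta(s)=\int_0^s\frac{\cosh^2s'}{\cosh^2s}\,(F-\zeta^2)(s')\,ds',
\]
and the kernel is at most $4e^{-2|s-s'|}$. By Young's inequality, on every subinterval containing $0$ the
quantity $M=\|\zeta\|_{L^\infty}+\|\zeta\|_{L^2(ds)}$ satisfies $M\leq C(\omega+M^2)$. It depends continuously on the
subinterval and vanishes when the subinterval is $\{0\}$. So $M\leq2C\omega$ on the whole interval if $\omega_0$ is
small. This proves \eqref{good}.

Since $|\psi|\leq C(1+W)$,
\[
\int_Ie_\e(\ph)=\int_I\erel-\int_I\eta'\psi(\ph)\leq\omega^2+C+C\e\int_Ie_\e(\ph).
\]
This gives the first bound in \eqref{all}. The second follows from \eqref{good} at good points, and from
the first bound and the Cauchy-Schwarz inequality at bad points. For the third, let
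$I'=\{z\in I:|\ph-\sgn z|>\frac12\}$. Then $|I'|^2/4\leq\int_{I'}|z|\,dz\leq4\omega^2$, and $\tau(\ph)=\sgn z$ outside
$I'$. Thus $\int_I|\tau(\ph)-\sgn z|\leq C\omega$. Finally, $\int_I|S(\ph)|\leq C\omega$ by \eqref{tau} and the second
bound.
\end{proof}

\begin{lemma}\label{global}
For $0<\varrho\leq\ell$ and $\zeta\in C^1(\overline\Omega)$ we have
\begin{gather}
\|\ph-u^0\|_1+\|\ph-u^0\|_*+\|\ph-u^0\|_2^2+\|\psi(\ph)-\sigma u^0\|_1\leq C\delta,\label{g1}\\
\int_\Omega\big(|1-\ph^2|+\e|\nabla\ph|\big)\leq C(\e+\sqrt\e\,\delta),\label{g2}\\
\int_\Omega|d|\,|\psi(\ph)-\sigma u^0|\leq C\Evol+C\e\delta^2,\label{g3}\\
\int_{\{|d|>\varrho\}}e_\e(\ph)\leq C_\varrho\delta^2,\qquad
\Big|\int_\Omega\zeta e_\e(\ph)-2\sigma\int_\Gamma\zeta\Big|\leq C\|\zeta\|_{C^1}\delta,\label{g4}\\
\|e_\e(u)-e_\e(\ph)\|_1+\e\|\nabla u\otimes\nabla u-\nabla\ph\otimes\nabla\ph\|_1\leq C\delta.\label{g5}
\end{gather}
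\end{lemma}

\begin{proof}
By definition, $\int_{\Omega\setminus U}(e_\e(\ph)+|\ph-u^0|^2)\leq C\delta^2$. By \eqref{all} and the one-dimensional
Sobolev inequality, for $\zeta\in H^1(\Omega)$,
\[
\int_\Omega|\ph-u^0||\zeta|\leq C\int_\Sigma\omega\,\sup_I|\zeta|\,dy+C\delta\|\zeta\|_2\leq C\delta\|\zeta\|_{H^1}.
\]
This bounds the first two terms in \eqref{g1}. The set $\{|\ph|>2\}$ does not meet the segments
$\{y\}\times I$ with $y$ good, so \eqref{all} gives $\int_{\{|\ph|>2\}}W(\ph)\leq C\e\delta^2$. On this set
$|\ph-u^0|^2+|\psi(\ph)-\sigma u^0|\leq CW(\ph)$. On its complement,
\[
|\psi(\ph)-\sigma u^0|=\tfrac13|\ph-u^0|^2|\ph+2u^0|\leq C|\ph-u^0|^2\leq C|\ph-u^0| .
\]
This proves \eqref{g3} and the rest of \eqref{g1}. Estimate \eqref{g2} follows from \eqref{all} and
$\e|\nabla\ph|\leq|1-\ph^2|+\sqrt\e|Z|$.

The second bound in \eqref{g4} follows from \eqref{measure} and \eqref{g1}. For the first, take
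$\zeta=1-\eta(2\ell d/\varrho)$ in \eqref{measure} and use \eqref{g3}. Finally, \eqref{p} and
$|W'(s)|\leq2|1-s^2|+4W(s)$ give
\begin{equation}\label{pointwise}
|e_\e(u)-e_\e(\ph)|+\e|\nabla u\otimes\nabla u-\nabla\ph\otimes\nabla\ph|
\leq C\big(\e+\e^2|\nabla\ph|+|1-\ph^2|+W(\ph)\big).
\end{equation}
Since $\int_\Omega W(\ph)\leq C\e$ by \eqref{g4}, estimate \eqref{g5} follows from \eqref{g2}.
\end{proof}

\section{An optimal shift of the interface}\label{shift}

Let $a(y,t)=-V(X(y,0,t),t)\,J(y,0,t)$, and fix the constants
\[
C_1=2\operatorname{Lip}(S)\sup_{\Sigma\times[0,T]}|a|,\qquad K=1+6\sup_{\Sigma\times[0,T]}|a|+36NC_1 .
\]
We extend $\ph$ to $\Sigma\times\R$ by $\hat\ph=\eta\ph+(1-\eta)\sgn z$. For $r\in\R$ and $h\in W^{1,4}(\Sigma)$ we
define
\begin{gather}
m(y,r)=\int_\R(\hat\ph-q_r)(K-aq_r)\,dz,\label{m}\\
\mathcal J(h)=\int_\Sigma\Big(\frac\e2|\nabla h|^2+\frac14|\nabla h|^4+\int_0^{h(y)}m(y,r)\,dr\Big)dy,
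\qquad\mathcal N=-\inf_h\mathcal J(h).\label{J}
\end{gather}
We write $q_h$ for the function $q_{h(y)}(z)$.

\begin{lemma}[Main Lemma]\label{mainlemma}
We have $0\leq\mathcal N\leq C\delta^2$, and $\mathcal J$ has a minimizer $h$ such that
\begin{equation}\label{mainest}
\|h\|^2_{H^1(\Sigma)}+\int_\Sigma\int_I|\ph-q_h|^2\,dz\,dy\leq C\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{1.} \emph{Estimates for $m$.} The tangential derivatives of $\ph$ are well controlled only where
$\ph$ is away from $\pm1$. We therefore split $m=m_1+m_2$, where
\begin{align*}
m_1(y,r)&=\int_\R\big(\hat\tau-\tau(q_r)\big)(K-aq_r)\,dz,\qquad\hat\tau=\eta\tau(\ph)+(1-\eta)\sgn z,\\
m_2(y,r)&=\int_\R\big(\eta S(\ph)-S(q_r)\big)(K-aq_r)\,dz .
\end{align*}
By \eqref{all} and $\int_\R|q_r-\sgn z|\,dz\leq2|r|+C\e$,
\begin{equation}\label{L1}
\int_\R\big(|\hat\ph-q_r|+|\hat\tau-\tau(q_r)|\big)dz\leq C(\omega+|r|).
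\end{equation}
The functions $\partial_zq_r=-\partial_rq_r$ and $\partial_z\tau(q_r)$ are nonnegative and have integral $2$. Also
$|\hat\tau-\tau(q_r)|\leq2$. Hence
\begin{equation}\label{mono}
\partial_rm_1\geq2(K-|a|)-4|a|\geq K .
\end{equation}
The vectors $\partial_yX$ are orthogonal to $\xi$, so $|\nabla_y\ph|\leq C|Z|/\sqrt\e$. By \eqref{tau} and \eqref{all},
\[
\int_I|\nabla_y\tau(\ph)|\,dz\leq C\int_I|Z|\sqrt{W(\ph)/\e}\,dz\leq C(\omega+\omega^2).
\]
Together with \eqref{L1}, this gives
\begin{equation}\label{tang}
|\nabla_ym_1(y,r)|\leq C(\omega+\omega^2+|r|).
\end{equation}

Suppose that $y$ is good. For $|z|\geq\ell$, the profile $q_{r_y}$ is exponentially close to $\sgn z$. Since
$\omega\geq\e$, \eqref{good} gives
\[
\int_\R\big(|\hat\ph-q_{r_y}|+|\eta S(\ph)-S(q_{r_y})|\big)dz\leq C\sqrt\e\,\omega .
\]
The function $q_{r_y}-q_r$ has a constant sign and has integral $2(r-r_y)$. Therefore
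\begin{equation}\label{center}
K|r-r_y|\leq|m(y,r)|+C\sqrt\e\,\omega\qquad\text{if $y$ is good.}
\end{equation}
Since $\int_\R(S(q_{r_y})-S(q_r))\,dz=0$, we also have $|m_2|\leq C\sqrt\e\,\omega+C_1|r-r_y|$ at good points.
At a.e.\ point, \eqref{tau} and \eqref{all} give $|m_2|\leq C(\e+\sqrt\e\,\omega)$, and at bad points this is at most
$C\sqrt\e\,\omega$. By the choice of $K$, we conclude that for a.e.\ $y$ and all $r$,
\begin{equation}\label{m2}
|m_2|\leq C\omega,\qquad|m_2|\leq C\sqrt\e\,\omega+\frac{|m|}{36N}.
\end{equation}

\textbf{2.} \emph{Existence.} By \eqref{L1}, \eqref{mono} and \eqref{m2},
\begin{equation}\label{coerc}
|m(y,r)|\leq C(\omega+|r|),\qquad r\,m(y,r)\geq Kr^2-C\omega|r| .
\end{equation}
Hence $\int_0^hm\,dr\geq\frac K4h^2-C\omega^2$, and the direct method gives a minimizer. Since
$\mathcal J(0)=0$, we get $0\leq\mathcal N\leq C\delta^2$, and every minimizer satisfies
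\begin{equation}\label{energy}
\int_\Sigma\big(\e|\nabla h|^2+|\nabla h|^4+h^2\big)\leq C\delta^2 .
\end{equation}

It suffices to prove \eqref{mainest} for smooth $\ph$. Indeed, if smooth functions $\ph_k$ converge to $\ph$ in
$H^1\cap L^4$, then $\delta_k\to\delta$ and $\sup_r|m^{(k)}(\cdot,r)-m(\cdot,r)|\to0$ in $L^2(\Sigma)$, where $\delta_k$ and
$m^{(k)}$ are defined from $\ph_k$. A subsequence of the corresponding minimizers converges weakly in $W^{1,4}$
and strongly in $L^2$. The limit minimizes $\mathcal J$ and inherits \eqref{mainest}.

So let $\ph$ be smooth. Then $m$ is smooth and $\omega$ is bounded. By \eqref{coerc} and truncation, a minimizer
$h$ is bounded. It solves
\begin{equation}\label{EL}
\dv A=m(y,h),\qquad A=(\e+|P|^2)P,\qquad P=\nabla h .
\end{equation}
For fixed $\e>0$, this is a nondegenerate elliptic equation with standard growth. Thus $h\in C^{1,\alpha}$ by
\cite[Chapter 4]{LU}, and $h$ is smooth by Schauder theory. We use this only qualitatively.

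\textbf{3.} \emph{The gradient estimate.} We test \eqref{EL} with $\dv Y$, where $Y=P/\sqrt{1+|P|^2}$. On the
closed manifold $\Sigma$, two integrations by parts give
\begin{equation}\label{Bochner}
\int_\Sigma m(y,h)\dv Y=\int_\Sigma\dv A\,\dv Y=\int_\Sigma\big(\tr(\nabla A\,\nabla Y)+\operatorname{Ric}(A,Y)\big).
\end{equation}
Let $H$ be the Hessian of $h$. Then $\nabla A=M_1H$ and $\nabla Y=M_2H$, where
\[
M_1=(\e+|P|^2)\mathrm{Id}+2P\otimes P,\qquad M_2=\frac{\mathrm{Id}-Y\otimes Y}{\sqrt{1+|P|^2}} .
\]
Since $0\leq M_2\leq\mathrm{Id}$,
\[
\tr(\nabla A\,\nabla Y)\geq(\e+|P|^2)\tr(HM_2H)\geq G^2,\qquad G:=(\e+|P|^2)^{1/2}|\nabla Y| .
\]
We have $|\dv Y|\leq\sqrt N(\e+|P|^2)^{-1/2}G$. Where $|P|\leq1$ we have $M_2\geq\frac13\mathrm{Id}$, and so
\begin{equation}\label{mG}
|m(y,h)|=|\tr(M_1H)|\leq9\sqrt N\,(\e+|P|^2)^{1/2}G\qquad\text{if }|P|\leq1 .
\end{equation}
Use the first bound in \eqref{m2} where $|P|>1$, and the second bound with \eqref{mG} where $|P|\leq1$. In both
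cases,
\[
|m_2(y,h)\dv Y|\leq\tfrac14G^2+C\omega G\leq\tfrac12G^2+C\omega^2 .
\]
In the term with $m_1$ we integrate by parts. Using \eqref{mono}, \eqref{tang}, $|Y|\leq1$, $|Y|^2\leq P\cdot Y$ and
\eqref{energy}, we find
\[
\int_\Sigma m_1(y,h)\dv Y\leq-K\int_\Sigma P\cdot Y+C\int_\Sigma(\omega+\omega^2+|h|)|Y|
\leq-\frac K2\int_\Sigma P\cdot Y+C\delta^2 .
\]
The curvature term in \eqref{Bochner} is $O(\delta^2)$ by \eqref{energy}, because $|A||Y|\leq\e|P|^2+|P|^4$. Thus
$\int_\Sigma(G^2+P\cdot Y)\leq C\delta^2$. Since $|P|^2\leq2P\cdot Y+|P|^4$, we obtain
\begin{equation}\label{GP}
\int_\Sigma\big(G^2+|P|^2\big)\leq C\delta^2 .
\end{equation}

\textbf{4.} \emph{Distance to the shifted profile.} If $y$ is bad or $|P|>1$, then by \eqref{all}
\[
\int_I|\ph-q_h|^2dz\leq C+C\int_IW(\ph)\,dz\leq C(1+\omega^2)\leq C(|P|^2+\omega^2).
\]
If $y$ is good and $|P|\leq1$, then \eqref{center} and \eqref{mG} give
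$|h-r_y|\leq C|P|G+C\sqrt\e\,(G+\omega)$. Moreover,
\[
\int_\R|q_h-q_{r_y}|^2dz\leq4\min\big\{|h-r_y|,\ |h-r_y|^2/\e\big\}.
\]
For $\alpha,\beta\geq0$ we have $\min\{\alpha+\beta,(\alpha+\beta)^2/\e\}\leq2\alpha+4\beta^2/\e$. With \eqref{good}, this yields
\[
\int_I|\ph-q_h|^2dz\leq C\big(|P|G+G^2+\omega^2\big).
\]
Now \eqref{mainest} follows from \eqref{omega}, \eqref{energy} and \eqref{GP}.
\end{proof}

We use $h$ to move the corner of $\mu^0$. Let $L(z)=\e\log(2\cosh(z/\e))$ and $\gamma(z)=L(z)-|z|$. Then
$L'=q_0$ and $0\leq\gamma\leq\e\exp(-2|z|/\e)$. Define $\Psi=\Psi_h\in H^1(\Omega)$, supported in $U$, by
\begin{equation}\label{Psi}
\Psi=\frac\eta J\Big(Kh+a\big(L(z-h)-|z|\big)\Big)=\frac\eta J\Big(\int_0^h(K-aq_r)\,dr+a\gamma\Big).
\end{equation}

\begin{lemma}\label{potential}
Let $h$ be given by Lemma \ref{mainlemma}. Then
\begin{equation}\label{Psiest}
\|\Psi\|_2+\|\nabla\Psi+(\ph-u^0)B\|_2\leq C\delta .
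\end{equation}
If moreover $u\in H^2\cap L^6$ and $\mu=-\e\Delta u+\e^{-1}W'(u)\in H^1$, then $g=\mu-\mu^0-\Psi$ satisfies
\begin{equation}\label{mean}
\|g\|_{H^1}\leq C(\|\nabla g\|_2+\delta).
\end{equation}
\end{lemma}

\begin{proof}
We have $|L(z-h)-|z||\leq|h|+\e$. So, in $U$, $|\Psi|\leq C(|h|+\e)$ and
\[
\nabla\Psi=\frac{\eta a}J(q_h-\sgn z)\nabla d+O(|h|+|\nabla h|+\e).
\]
By the definition of $a$, the smooth field $J^{-1}\eta a\nabla d+B$ vanishes at $z=0$, so it is $O(|z|)$. Considering
$|z|\leq2|h|$ and $|z|>2|h|$ separately, we see that $|z||q_h-\sgn z|\leq C(|h|+\e)$. Therefore
\[
\nabla\Psi+(\ph-u^0)B=(\ph-q_h)B+O(|h|+|\nabla h|+\e)\qquad\text{in }U.
\]
Since $\int_{\Omega\setminus U}|\ph-u^0|^2\leq C\delta^2$, estimate \eqref{Psiest} follows from \eqref{mainest}.

For \eqref{mean} we must bound $\overline g$. The tensor $e_\e(u)\mathrm{Id}-\e\nabla u\otimes\nabla u$ has divergence
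$\mu\nabla u$. Testing with $\xi$ and using \eqref{g5}, we get
\[
\int_\Omega u\dv(\mu\xi)=\int_\Omega\big(e_\e(\ph)\dv\xi-\e\nabla\ph\cdot(\nabla\xi)\nabla\ph\big)+O(\delta).
\]
For $|d|\leq\ell$ we have $\nabla\xi=\nabla^2d$ and $(\nabla^2d)\xi=0$, so $\e\nabla\ph\cdot(\nabla\xi)\nabla\ph=Z\cdot(\nabla^2d)Z$.
Hence \eqref{g4} and \eqref{g1} give
\[
\int_\Omega u\dv(\mu\xi)=2\sigma\int_\Gamma\kappa+O(\delta)=\int_\Omega u^0\dv(\mu^0\xi)+O(\delta)
=\int_\Omega u\dv(\mu^0\xi)+O(\delta).
\]
By \eqref{Psiest} and \eqref{g1}, $|\int_\Omega u\dv(\Psi\xi)|\leq C\delta+C\int_\Omega|u||\ph-u^0|\leq C\delta$. Thus
$\int_\Omega u\dv(g\xi)=O(\delta)$, and the Poincar\'e inequality yields
\[
\Big|\,\overline g\int_\Omega u\dv\xi\,\Big|\leq C(\delta+\|\nabla g\|_2).
\]
Since $\int_\Omega u\dv\xi=-2\Hn(\Gamma)+O(\delta)$, we obtain \eqref{mean} if $\delta_*$ is small.
\end{proof}

The Main Lemma also gives an interpolation inequality for $\Evol$.

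\begin{lemma}\label{interp}
For every $\nu>0$ there are $C_\nu,\delta_\nu>0$ such that, if $\delta<\delta_\nu$, then
\[
\Evol\leq\nu\delta^2+C_\nu\big(\|\ph-u^0\|_*^2+\e^2\big).
\]
\end{lemma}

\begin{proof}
Let $0<\varrho\leq\ell$. On $\Omega_\varrho=\{|d|>\varrho\}$, the function $F=\tau(\ph)-u^0$ satisfies
$|F|\leq\min\{2,8|\ph-u^0|^2\}$ and $|\nabla F|\leq Ce_\e(\ph)$. By \eqref{g4},
$\|F\|_{W^{1,1}(\Omega_\varrho)}\leq C_\varrho\delta^2$. Since $F^2\leq2|F|^{N/(N-1)}$, the Sobolev inequality and
\eqref{tau} give
\begin{equation}\label{far}
\int_{\Omega_\varrho}|\ph-u^0|^2\leq2\int_{\Omega_\varrho}\big(F^2+S(\ph)^2\big)
\leq C_\varrho\big(\delta^{2N/(N-1)}+\e\delta^2\big).
\end{equation}

Near $\Gamma$, put $\eta_\varrho(z)=\eta(\ell z/\varrho)$ and $s_h=\sgn(z-h)$. Then
\[
|z||s_h-\sgn z|^2\leq2h(\sgn z-s_h),\qquad\int_\R(|z|+|h|)|q_h-s_h|\,dz\leq C\e(|h|+\e).
\]
Hence
\[
\int_{-\varrho}^\varrho|z||\ph-\sgn z|^2dz\leq3\varrho\int_I|\ph-q_h|^2dz+C\e(|h|+\e)
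+6\int_I\eta_\varrho h\,(\sgn z-s_h)\,dz .
\]
In the last integral write $\sgn z-s_h=(\sgn z-\ph)+(\ph-q_h)+(q_h-s_h)$, and integrate over $\Sigma$. The
first part is the pairing of $u^0-\ph$ with $\eta_\varrho h/J$, whose $H^1(\Omega)$ norm is at most $C_\varrho\delta$. The
second part is at most $C\sqrt\varrho\,\delta^2$ by \eqref{mainest}, and the third is at most $C\e\delta$. So
\begin{equation}\label{near}
\int_{\{|d|\leq\varrho\}}|d||\ph-u^0|^2\leq C\sqrt\varrho\,\delta^2+C\e\delta+C_\varrho\delta\|\ph-u^0\|_* .
\end{equation}
We combine \eqref{far} and \eqref{near}, choose first $\varrho$ and then $\delta_\nu$ small, and apply Young's
inequality.
\end{proof}

\section{Proof of Theorem \ref{rate}}\label{pfrate}

\subsection{The modified relative energy}
Define
\begin{gather*}
\mathcal B(u,t)=\Eloc(u)-\int_\Omega\mu^0u+\int_\Omega\Big(\frac{2p^2}\e+\sigma\theta u^0\Big),\qquad
\mathcal S(u,t)=\int_\Sigma\int_Ia\eta\gamma\ph\,dz\,dy,\\
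\mathcal F=\mathcal B+\mathcal N-\mathcal S+\Lambda\big(\|\ph-u^0\|_*^2+\e^2\big).
\end{gather*}

\begin{lemma}\label{equiv}
The constants $\Lambda$ and $\delta_*$ can be chosen so that $\frac12\delta^2\leq\mathcal F\leq C\delta^2$ whenever
$\delta<\delta_*$.
\end{lemma}

\begin{proof}
We have $\mu^0=4p/\e$, $W'(\ph)-4\ph=-6\psi(\ph)$, and
\[
W(\ph+p)=W(\ph)+W'(\ph)p+\big(2-3(1-\ph^2)\big)p^2+2\ph p^3+\tfrac12p^4 .
\]
Since $\Eloc(\ph)=\Erel-\int_\Omega\psi(\ph)\dv\xi$, we obtain the identity
\begin{equation}\label{Brep}
\mathcal B=\Erel-\int_\Omega\theta\,(\psi(\ph)-\sigma u^0)+R,
\end{equation}
where
\[
R=\int_\Omega\Big(\e\nabla\ph\cdot\nabla p+\frac\e2|\nabla p|^2
+\frac1\e\big(-3(1-\ph^2)p^2+2\ph p^3+\tfrac12p^4\big)\Big).
\]
By \eqref{p}, \eqref{g2}, the bound on $\gamma$, and $|\ph|\leq1+|1-\ph^2|$,
\begin{equation}\label{R}
|R|+\int_\Sigma\int_I\gamma|\ph|\,dz\,dy\leq C\e\int_\Omega\big(\e+\e|\nabla\ph|+|1-\ph^2|\big)
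\leq C\e^2+C\e\delta^2 .
\end{equation}
With \eqref{theta} and \eqref{g3}, this gives
\[
|\mathcal B-\mathcal S-\delta^2|\leq C_2\big(\Evol+\e^2+\e\delta^2\big)
\]
for some constant $C_2$. The lower bound follows from $\mathcal N\geq0$ and Lemma \ref{interp} with
$\nu=1/(4C_2)$. The upper bound follows from Lemma \ref{mainlemma} and \eqref{g1}.
\end{proof}

\subsection{The time derivative}
Now let $u=u^\e(t)$ solve \eqref{OK}. Then $\delta=\delta(t)$ is continuous, and for a.e.\ $t$
\[
D_t\ph=\partial_tu-\partial_tp+B\cdot\nabla\ph\in(H^1(\Omega))^* .
\]

\begin{lemma}\label{deriv}
On a compact time interval where $\delta<\delta_*$, the functions $\mathcal B$, $\mathcal N-\mathcal S$ and
$\|\ph-u^0\|_*^2$ are absolutely continuous. For a.e.\ $t$,
\begin{align}
\frac d{dt}\mathcal B&=\langle D_t\ph,\mu-\mu^0\rangle+O(\delta^2),\label{d1}\\
\frac d{dt}(\mathcal N-\mathcal S)&=-\langle D_t\ph,\Psi_h\rangle+O(\delta^2),\label{d2}\\
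\frac d{dt}\|\ph-u^0\|_*^2&=2\langle D_t\ph,k\rangle+O(\delta^2).\label{d3}
\end{align}
Here $h$ is given by Lemma \ref{mainlemma} at time $t$, and $k$ solves $k-\Delta k=\ph-u^0$ with
$\partial_nk=0$, so that $\|k\|_{H^1}=\|\ph-u^0\|_*\leq C\delta$.
\end{lemma}

\begin{proof}
\textbf{1.} By the chain rule of Section \ref{weak}, $\frac d{dt}\mathcal B=\langle D_t\ph,\mu-\mu^0\rangle+\mathcal T$,
where
\[
\mathcal T=(\partial_t\mathcal B)(u,t)+\int_\Omega(\mu-\mu^0)(\partial_tp-B\cdot\nabla\ph).
\]
We claim that $|\mathcal T|\leq C\delta^2$ for every $u\in H^2\cap L^6$ with $\partial_nu=0$ and $\delta<\delta_*$. Both sides
are continuous on $H^2\cap L^6$. After regularizing by the Neumann heat semigroup, we may therefore assume
that $u$ is smooth.

Let $\tilde\ph(s)$ be the transport of $\ph$ by the flow of $B$, with $\tilde\ph(t)=\ph$, and let
$\tilde u=\tilde\ph+p$. Then $\tilde u(t)=u$ is smooth and $D_t\tilde u=D_tp$ is continuous and piecewise smooth. So
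$\tilde u$ is differentiable in $H^1\cap L^4$ at $s=t$, with derivative $\partial_tp-B\cdot\nabla\ph$. Thus
\[
\mathcal T=\frac d{ds}\Big|_{s=t}\mathcal B(\tilde u(s),s).
\]
We compute this derivative from \eqref{Brep}, using $\frac d{ds}\int F=\int(D_tF+F\dv B)$. Along the path,
$D_t\tilde\ph=0$, $D_tu^0=0$ and $D_t\nabla\tilde\ph=-(\nabla B)^{\mathsf T}\nabla\tilde\ph$. By \eqref{xi} and
\eqref{square}, we get $D_tZ=-(\nabla B)^{\mathsf T}Z$ and $|D_t\erel|\leq C\erel$. So the first term of
\eqref{Brep} contributes $O(\delta^2)$. So does the second, by \eqref{theta} and \eqref{g3}. By \eqref{p}, the
derivative of $R$ obeys the same bound \eqref{R} as $R$. This proves \eqref{d1}.

\textbf{2.} For a time-independent $h\in W^{1,4}(\Sigma)$, let $\mathcal G(h,t)=-\mathcal J(h)-\mathcal S$, evaluated
along the solution. By \eqref{m}, \eqref{J} and the second formula in \eqref{Psi},
\[
\mathcal G(h,t)=-\int_\Omega\ph\,\Psi_h\,dx+c(h,t),
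\]
where $c(h,t)$ does not involve $\ph$ and depends on $t$ only through $a$. In the coordinates $(y,z)$, the
function $J\Psi_h$ also depends on $t$ only through $a$. The map $t\mapsto\Psi_h$ is continuous in $H^1(\Omega)$ and
$C^1$ in $L^2(\Omega)$, with $\partial_t\Psi_h+\dv(\Psi_hB)=J^{-1}D_t(J\Psi_h)$. Hence $\mathcal G(h,\cdot)$ is absolutely
continuous. At each time where $u$ is differentiable in $(H^1)^*$, it is differentiable for all $h$ at once, and
\begin{equation}\label{dG}
\partial_t\mathcal G(h,t)=-\langle D_t\ph,\Psi_h\rangle
+\int_\Sigma\partial_ta\,\Big(\int_0^h\!\!\int_\R(\hat\ph-q_r)q_r\,dz\,dr-\int_I\eta\gamma\ph\,dz\Big)dy .
\end{equation}
By \eqref{L1} and \eqref{R}, the last term is $O(\delta^2+\|h\|^2_{L^2(\Sigma)})$.

Now $\mathcal N-\mathcal S=\max_h\mathcal G(h,t)$. By Lemma \ref{mainlemma}, the maximum may be restricted to
$\|h\|_{H^1}\leq C$. For these $h$, \eqref{dG} is bounded by $C(1+\|\partial_tu\|_*)$, which is integrable in time. So
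$\mathcal N-\mathcal S$ is absolutely continuous. Let $t$ be an interior time at which both $\mathcal N-\mathcal S$ and $u$
are differentiable, and let $h$ be given by Lemma \ref{mainlemma} at that time. The function
$s\mapsto(\mathcal N-\mathcal S)(s)-\mathcal G(h,s)$ is nonnegative and vanishes at $s=t$. Its derivative there is
zero, so \eqref{dG} gives \eqref{d2}.

\textbf{3.} By \eqref{weakMS},
\[
\frac12\frac d{dt}\|\ph-u^0\|_*^2=\langle\partial_t(\ph-u^0),k\rangle
=\langle D_t\ph,k\rangle+\int_\Omega(k-\Delta k)\dv(kB).
\]
We have $k\in H^2$ and
\[
-\int_\Omega\Delta k\,B\cdot\nabla k=\int_\Omega\Big(\nabla k\cdot(\nabla B)\nabla k-\frac12|\nabla k|^2\dv B\Big).
\]
Therefore $\int_\Omega(k-\Delta k)\dv(kB)=O(\|k\|^2_{H^1})$, which proves \eqref{d3}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{rate}]
We work first on a time interval starting at $0$ on which $\delta<\delta_*$. Subtracting \eqref{weakMS} from
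\eqref{weakOK}, we find
\begin{equation}\label{flux}
\langle D_t\ph,\zeta\rangle=-\int_\Omega j\cdot\nabla\zeta+\int_\Omega\rho\,\zeta\qquad\text{for all }\zeta\in H^1(\Omega),
\end{equation}
where
\[
j=\nabla(\mu-\mu^0)+(\ph-u^0)B,\qquad
\rho=-(\ph-u^0)\dv B-\lambda\big(u-u^0-\overline{u-u^0}\big)-\partial_tp .
\]
By \eqref{g1} and \eqref{p}, $\|\rho\|_*\leq C\delta$. By \eqref{Psiest}, $\|j-\nabla g\|_2\leq C\delta$, where
$g=\mu-\mu^0-\Psi$. Lemma \ref{deriv}, \eqref{flux} and \eqref{mean} now give, for a.e.\ $t$,
\begin{align*}
\frac d{dt}\mathcal F&=\langle D_t\ph,g+2\Lambda k\rangle+O(\delta^2)\\
&\leq-\|\nabla g\|_2^2+C\delta\big(\|\nabla g\|_2+\delta\big)\leq-\frac12\|\nabla g\|_2^2+C\delta^2 .
\end{align*}
By Lemma \ref{potential}, $\|j\|_2+\|\mu-\mu^0\|_2\leq C(\|\nabla g\|_2+\delta)$. With Lemma \ref{equiv}, we arrive at an
inequality that no longer involves the choice of $h$:
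\[
\frac d{dt}\mathcal F+c\big(\|j\|_2^2+\|\mu-\mu^0\|_2^2\big)\leq C\mathcal F .
\]
Gronwall's lemma gives a constant $C_3\geq1$ such that
\begin{equation}\label{final}
\delta(t)^2+\int_0^t\big(\|j\|_2^2+\|\mu-\mu^0\|_2^2\big)ds\leq C_3^2\delta_\e^2
\end{equation}
for as long as $\delta<\delta_*$. Take $\delta_0=\delta_*/(2C_3)$. Since $\delta(t)$ is continuous, it never reaches $\delta_*$,
and \eqref{final} holds on $[0,T]$. This proves \eqref{r1}.

We have $\|v^\e-v\|_{H^1}\leq C\|u-u^0\|_*$. So \eqref{r2} follows from \eqref{g1}, \eqref{g4}, \eqref{g5} and
$|u-\ph|\leq C\e$. Next, $w^\e-w=-(\mu-\mu^0)-\lambda(v^\e-v)$, and $\|\nabla(\mu-\mu^0)\|_2^2\leq2\|j\|_2^2+C\delta$ by
\eqref{g1}. So \eqref{final} implies \eqref{r3}.

Finally, $\mathbf V-B$ vanishes on $\Gamma$, so $|\mathbf V-B|\leq C_{\mathbf V}|d|$. For $\zeta\in H^1(\Omega)$,
\[
\Big|\int_\Omega\zeta(\mathbf V-B)\cdot\nabla\ph\Big|=\Big|\int_\Omega(\ph-u^0)\dv\big(\zeta(\mathbf V-B)\big)\Big|
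\leq C_{\mathbf V}\big(\Evol^{1/2}+\|\ph-u^0\|_*\big)\|\zeta\|_{H^1}.
\]
With \eqref{p} and \eqref{flux}, this gives $\|\partial_tu+\mathbf V\cdot\nabla u\|_*\leq\|j\|_2+C_{\mathbf V}\delta$.
Estimate \eqref{r4} follows from \eqref{final}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

\begin{proof}[Proof of Theorem \ref{main}]
We show that \eqref{A1} implies $\delta_\e\to0$. All functions are taken at $t=0$. The nonlocal energy is
continuous in $L^2$, so $\Eloc(u_0^\e)\to2\sigma\Hn(\Gamma(0))$. Let $\ph^\e=u_0^\e-p$. Inequality
\eqref{pointwise} uses only \eqref{p}, so it also holds with $u$ and $\ph$ exchanged. It gives
$\Eloc(\ph^\e)-\Eloc(u_0^\e)=O(\sqrt\e)$.

The functions $\ph^\e$ converge to $u^0$ in $L^2$ and are bounded in $L^4$, so they converge in $L^3$. Thus
$\Evol\to0$ and $\psi(\ph^\e)\to\sigma u^0$ in $L^1$. Identity \eqref{measure} with $\zeta=1$ now shows that
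$\Erel\to0$. Hence $\delta_\e\to0$.

The convergence of $u^\e$, $v^\e$, $w^\e$ and of the energies follows from \eqref{r2} and \eqref{r3}. The
convergence of the measures follows from \eqref{r1}, \eqref{g4} and \eqref{g5}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{pfsharp}

\begin{proof}[Proof of Theorem \ref{sharp}]
\textbf{(i)} For the data \eqref{data}, $\ph=\tanh(d/\e)$ and $\erel=0$ on $\{|d|\leq\ell\}$. Elsewhere $\erel$ is
exponentially small. Since $|\ph-u^0|\leq2\exp(-2|d|/\e)$, we have $\Evol\leq C\e^2$. Thus $\delta_\e\leq C\e$.

For the lower bounds, recall that $\delta(t)<\delta_*$ on $[0,T]$. If $\delta_*$ is small, then by \eqref{omega} the good
points fill at least half of $\Sigma$. For good $y$ and $|z-r_y|\leq\e/4$, \eqref{good} gives $|\ph|\leq\frac12$, and
hence $|u^\e|\leq\frac34$. This interval has length $\e/2$, and the integral of $|z|$ over it is at least $\e^2/16$.
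Integrating over the good points gives the three bounds.

\textbf{(ii)} For $r=(r_1,r_2)$ with $0<r_1<r_2\leq1$, let $u_r=1$ in the shell $\{r_1<|x|<r_2\}$ and $u_r=-1$
elsewhere in $B_1$. Thus $u^0=u_{(r_0,1)}$. The potential $v_r$ of $u_r$ is radial, and
\[
v_r'(s)=\frac2N\Big(r_1^Ns^{1-N}-(1-r_2^N+r_1^N)s\Big)\qquad\text{for }r_1<s<r_2 .
\]
Suppose that $r_2<1$. Then $\kappa=(N-1)/r_1$ on the inner sphere and $\kappa=-(N-1)/r_2$ on the outer one. The
function $w$ in \eqref{MS} is locally constant outside the shell. Inside it, $w'(s)=-\alpha(r)s^{1-N}$, where
\[
\alpha(r)=\Big(\int_{r_1}^{r_2}s^{1-N}ds\Big)^{-1}
\Big(\sigma(N-1)\Big(\frac1{r_1}+\frac1{r_2}\Big)+\lambda\int_{r_1}^{r_2}v_r'(s)\,ds\Big).
\]
So \eqref{MS} reduces to the system
\begin{equation}\label{ODE}
\dot r_i=-\tfrac12\alpha(r)\,r_i^{1-N},\qquad i=1,2 .
\end{equation}
These formulas define a smooth function $\alpha$ in a neighborhood of $(r_0,1)$ in $\R^2$. When $r_2=1$ we have
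$v_r'\geq0$ in the shell, so $\alpha(r_0,1)>0$.

Let $r(t)$ and $r^k(t)$ solve \eqref{ODE} with $r(0)=(r_0,1)$ and $r^k(0)=(r_0,1-1/k)$. There is $T>0$ such that,
for large $k$, these solutions exist on $[0,T]$, have strictly decreasing components, and $r^k\to r$ uniformly.
Each $r^k$ defines a smooth solution of \eqref{MS} on $[0,T]$, with interface $\Gamma^k(t)$. Apply Theorem
\ref{rate} to this solution, with the corresponding data \eqref{data}. We can choose $\e_k\leq1/k$ so that
\[
\sup_{0\leq t\leq T}\|u^{\e_k}(t)-u_{r^k(t)}\|_2+|E_{\e_k}(u_0^{\e_k})-E(\Gamma^k(0))|\leq\frac1k .
\]
Then $u_0^{\e_k}\to u^0$ in $L^2$, and $E_{\e_k}(u_0^{\e_k})\to E(\partial B_{r_0})+2\sigma\Hn(\partial B_1)$. For
$t\in(0,T]$ we have $u^{\e_k}(t)\to u_{r(t)}$, which differs from $u^0$ because $r_1(t)<r_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} N. D. Alikakos, P. W. Bates and X. Chen, Convergence of the Cahn-Hilliard equation to the
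Hele-Shaw model, \emph{Arch. Rational Mech. Anal.} 128 (1994), 165--205.

\bibitem{Brezis} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les
espaces de Hilbert}, North-Holland, 1973.

\bibitem{CCO} E. A. Carlen, M. C. Carvalho and E. Orlandi, Approximate solutions of the Cahn-Hilliard
equation via corrections to the Mullins-Sekerka motion, \emph{Arch. Ration. Mech. Anal.} 178 (2005), 1--55.

\bibitem{Chen} X. Chen, Global asymptotic limit of solutions of the Cahn-Hilliard equation,
\emph{J. Differential Geom.} 44 (1996), 262--311.

\bibitem{DK} D. De Gennaro and A. Kubin, Dynamical stability for the periodic modified Mullins-Sekerka
flow, arXiv:2609.37201.

\bibitem{EN} J. Escher and Y. Nishiura, Smooth unique solutions for a modified Mullins-Sekerka model
arising in diblock copolymer melts, \emph{Hokkaido Math. J.} 31 (2002), 137--149.

\bibitem{FH} P. C. Fife and D. Hilhorst, The Nishiura-Ohnishi free boundary problem in the 1D case,
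\emph{SIAM J. Math. Anal.} 33 (2001), 589--606.

\bibitem{FHLS} J. Fischer, S. Hensel, T. Laux and T. M. Simon, A weak-strong uniqueness principle for the
Mullins-Sekerka equation, arXiv:2404.02682.

\bibitem{FLS} J. Fischer, T. Laux and T. M. Simon, Convergence rates of the Allen-Cahn equation to mean
curvature flow: a short proof based on relative entropies, \emph{SIAM J. Math. Anal.} 52 (2020), 6222--6233.

\bibitem{Henry} M. Henry, Singular limit of a fourth-order problem arising in the microphase separation of
diblock copolymers, \emph{Adv. Differential Equations} 6 (2001), 1049--1114.

\bibitem{HS} S. Hensel and K. Stinson, Weak solutions of Mullins-Sekerka flow as a Hilbert space gradient
flow, \emph{Arch. Ration. Mech. Anal.} 248 (2024), Paper No. 8.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations},
Academic Press, 1968.

\bibitem{LeCH} N. Q. Le, A Gamma-convergence approach to the Cahn-Hilliard equation,
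\emph{Calc. Var. Partial Differential Equations} 32 (2008), 499--522.

\bibitem{Le} N. Q. Le, On the convergence of the Ohta-Kawasaki equation to motion by nonlocal
Mullins-Sekerka law, \emph{SIAM J. Math. Anal.} 42 (2010), 1602--1638; arXiv:0912.0219.

\bibitem{NO} Y. Nishiura and I. Ohnishi, Some mathematical aspects of the micro-phase separation in diblock
copolymers, \emph{Phys. D} 84 (1995), 31--39.

\bibitem{OK} T. Ohta and K. Kawasaki, Equilibrium morphology of block copolymer melts,
\emph{Macromolecules} 19 (1986), 2621--2632.

\bibitem{OW} F. Otto and M. G. Westdickenberg, Relaxation to equilibrium in the one-dimensional
Cahn-Hilliard equation, \emph{SIAM J. Math. Anal.} 46 (2014), 720--756.

\bibitem{Pego} R. L. Pego, Front migration in the nonlinear Cahn-Hilliard equation,
\emph{Proc. Roy. Soc. London Ser. A} 422 (1989), 261--278.

\bibitem{SS} E. Sandier and S. Serfaty, Gamma-convergence of gradient flows with applications to
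Ginzburg-Landau, \emph{Comm. Pure Appl. Math.} 57 (2004), 1627--1672.

\bibitem{Stoth} B. Stoth, Convergence of the Cahn-Hilliard equation to the Mullins-Sekerka problem in
spherical symmetry, \emph{J. Differential Equations} 125 (1996), 154--183.

\end{thebibliography}

\end{document}
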